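\documentclass[11pt]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cor}{cor}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Res}{res}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\dbF}{\mathbb{F}}
\newcommand{\dbQ}{\mathbb{Q}}
\newcommand{\dbZ}{\mathbb{Z}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\grd}{\mathfrak{d}}
\newcommand{\gre}{\mathfrak{e}}
\newcommand{\grp}{\mathfrak{p}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

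\begin{document}

\title[Bogomolov's conjecture in positive characteristic]{Bogomolov's Conjecture for Maximal Pro-$p$ Galois Groups in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a field containing an algebraically closed field of positive characteristic, and let $p$ be a prime.
We prove that the closed commutator subgroup of the maximal pro-$p$ Galois group $G_F(p)$ is a free pro-$p$ group, as conjectured by Bogomolov.
The Kummerian property of Efrat and Quadrelli describes the quotient of $G_F(p)$ by this subgroup, and our theorem describes the subgroup itself.
No finiteness assumption is made on $F$ or on $G_F(p)$.
The proof uses the Frobenius map to show that a $\dbZ_p$-valued Steinberg symbol on a Kummer $p$-extension of $F$ is determined by its values on pairs with one entry in $F$.
\end{abstract}

\maketitle

\section{Introduction}

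Let $p$ be a prime and let $F$ be a field containing a root of unity of order $p$.
It is not known in general which pro-$p$ groups can occur as the maximal pro-$p$ Galois group $G_F(p)$.
Their finite subgroups have order at most $2$ \cite{Bec74}, and their mod $p$ cohomology rings are quadratic, by the Rost--Voevodsky theorem.

Efrat and Quadrelli \cite{EQ19} obtained a further restriction from Kummer theory.
Assume that $\sqrt{-1}\in F$ if $p=2$, let $\theta$ be the cyclotomic character, and put $\calG_F=(G_F(p),\theta)$.
Let $K(\calG_F)$ be the closed subgroup generated by the elements $h^{-\theta(g)}ghg^{-1}$, with $g\in G_F(p)$ and $h\in\Ker(\theta)$.
They prove in \cite[Th.~4.2]{EQ19} that $\calG_F$ is \emph{Kummerian}, meaning that $\Ker(\theta)/K(\calG_F)$ is a free abelian pro-$p$ group, and that $K(\calG_F)=G_E(p)$ for the radical extension $E=F(\sqrt[p^\infty]{F})$.

This determines $G_F(p)/K(\calG_F)$ and leaves open the structure of $K(\calG_F)$.
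If $F$ contains an algebraically closed field, then $\theta=1$ and $K(\calG_F)$ is the closed commutator subgroup of $G_F(p)$.
Bogomolov conjectured that it is then a free pro-$p$ group (\cite{Bog95}; see the introduction of \cite{QW22} for this formulation).
Positselski \cite{Pos05} extended the conjecture to arbitrary $\theta$; see also \cite[Remark~4.3(1)]{EQ19}.

Positselski verified the conjecture for global fields and showed that it would follow from a Koszulity conjecture for Milnor $K$-theory.
Further criteria are given in \cite{QW22} and \cite{Feu25}.
For the analogous question on absolute Galois groups there are results for two-variable Laurent series fields \cite{Har09} and for function fields of curves over PAC fields \cite{JP09}.
Quadrelli and Weigel \cite{QW22} proved freeness for pairs of elementary type, so Pstr\k{a}gowski's recent proof of the elementary type conjecture \cite{Pst26} settles the case where $G_F(p)$ is finitely generated.
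That case excludes the function fields of varieties of positive dimension, which were Bogomolov's original concern.

Here we prove Bogomolov's conjecture in positive characteristic.

\begin{mainthm}
Let $p$ be a prime, and let $F$ be any field containing an algebraically closed field of characteristic $\ell>0$.
Then the closed commutator subgroup of $G_F(p)$ is a free pro-$p$ group.
\end{mainthm}

In particular this applies to the function fields of varieties of every dimension over every algebraically closed field of positive characteristic.
For $\ell=p$ the group $G_F(p)$ is itself free \cite[Ch.~VI, \S1]{NSW08}, so we assume throughout that $\ell\neq p$.
We do not settle the case of characteristic $0$, nor Positselski's extension to fields without an algebraically closed subfield.

By the Merkurjev--Suslin theorem, the Main Theorem reduces to a statement on cyclic $p$-extensions $L=F(\xi)$, where $\xi$ is a radical: a homomorphism $K_2(L)\to\dbZ_p$ which kills $\{F^\times,L^\times\}$ is zero (Theorem~\ref{thm:cyclic}).
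When $[L:F]=p$ and $F$ has no nontrivial extension of smaller degree, this follows from a lemma of Bass and Tate \cite[Ch.~I, \S5]{BT73}.
We reach that situation by enlarging the base field, one extension of minimal degree at a time.
The difficulty is to preserve enough of the vanishing hypothesis at each step.
We do this using the fact that, for a suitable power $q$ of $\ell$, the $q$-th power of a linear expression $1-\alpha\xi$ is again linear in $\xi$.
This gives a relation between symbols (\S\ref{sec:symbols}), which forces the obstruction to depend only on certain valuations (\S\S\ref{sec:valuations}--\ref{sec:units}).
A $p$-adic estimate then shows that the obstruction vanishes (\S\ref{sec:families}).

Several ingredients have precedents.
The same property of the Frobenius map is exploited in discrete logarithm algorithms \cite{Jou14}.
In \S\ref{sec:units} we use that two companion matrices differ by a pseudo-reflection, as in the theory of hypergeometric groups \cite{BH89}, and we study transvections in a group normalized by a nonsplit torus; cf.\ \cite{KS10}.
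The use of polynomials without roots in residue fields to produce valuation rings and principal divisors comes from the theory of holomorphy rings \cite{Roq73}.

\section{Symbols}\label{sec:symbols}

A \emph{symbol} on a field $L$ will be a homomorphism $z\colon K_2(L)\to\dbZ_p$.
Equivalently, it is a bimultiplicative map $z\colon L^\times\times L^\times\to\dbZ_p$ with $z(x,1-x)=0$ for $x\neq0,1$.
It satisfies $z(x,-x)=0$, and since $\dbZ_p$ is torsion free, it is alternating.

For a finite extension $L'/L$ there is a transfer $\Cor\colon K_2(L')\to K_2(L)$ with the following properties \cite[\S7.3]{GS06}.
One has $\Cor\{x,x'\}=\{x,N_{L'/L}(x')\}$ for $x\in L^\times$ and $x'\in (L')^\times$, so that $\Cor\circ\Res$ is multiplication by $[L':L]$.
The transfer commutes with base change to an extension of $L$ which is linearly disjoint from $L'$.
If $L'/L$ is Galois, then $\Res\circ\Cor=\sum_{\sigma\in\Gal(L'/L)}\sigma$.

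Part (a) of the next lemma is the identity behind the Bass--Tate lemma.

\begin{lem}\label{lem:identities}
Let $z$ be a symbol on $L$, and let $y,y'\in L\setminus\{0,1\}$ be distinct.
\begin{enumerate}
\item[(a)] $z(1-y,1-y')=z(1-y/y',1-y')-z(1-y'/y,1-y)$.
\item[(b)] Suppose that $L$ has characteristic $\ell$, that $q$ is a power of $\ell$, and that $y'\neq y^q$. Put $m=(y'-y)/(y'-y^q)$. Then
\[
q\,z(m,1-y)=z\bigl(m(1-y/y')^{q-1},\,1-y'\bigr).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) With $r=y/y'$ we have
\[
\frac{1-y}{1-r}+\frac{1-y'}{1-r^{-1}}=1.
\]
Expand the resulting relation, using $z(1-r,1-r^{-1})=z(1-r,-(1-r)/r)=0$.

(b) As $1-y^q=(1-y)^q$, the left side of (a) for $(y^q,y')$ is $q$ times the left side for $(y,y')$.
Comparing the right sides gives
\[
q\,z\Bigl(\frac{1-y'/y}{1-y'/y^q},\,1-y\Bigr)=z\Bigl(\frac{(1-y/y')^q}{1-y^q/y'},\,1-y'\Bigr).
\]
The two fractions are $my^{q-1}$ and $m(1-y/y')^{q-1}$, and $z(y,1-y)=0$.
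\end{proof}

\section{Inert valuations}\label{sec:valuations}

The following setup is fixed in \S\S\ref{sec:valuations}--\ref{sec:families}.
Let $F$ be a perfect field containing $k=\bar\dbF_\ell$, and let $F\subseteq M\subset K\subseteq\bar F$.
Assume that $e=[K:M]$ is the least degree of a nontrivial finite extension of $M$.
Thus every polynomial over $M$ of degree less than $e$ splits.
Let $\xi\in\bar F\setminus K$ satisfy $\xi^n\in M$ for a power $n$ of $p$.
We assume that
\begin{equation}\label{eq:setup}
\begin{gathered}
\text{either }e<p,\quad\text{or}\\
e=p\text{ and, for some integer }j,\ K=M(\xi^{pj})\text{ and }\xi^{p^2j}\in M.
\end{gathered}
\end{equation}
Fix a power $q>1$ of $\ell$ such that $n\mid q-1$, and such that $ne^2\mid q-1$ if $\ell\nmid e$.
We write $N$ and $\Tr$ for the norm and trace of $K/M$.

By a valuation we mean a Krull valuation $v$ of $\bar F$, of any rank and possibly trivial, taken up to equivalence.
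Its value group is a $\dbQ$-vector space.
The residue fields of $M$ and $K$ are denoted by $M_v$ and $K_v$, and a bar denotes reduction.
The field $M_v$ is perfect and contains $k$.
By lifting polynomials, we see that it has no extension of degree $d$ with $1<d<e$.
Also, $v(M^\times)$ is $d$-divisible for $1\le d<e$.

We call $v$ \emph{inert} if $[K_v:M_v]=e$.
Then $v|_M$ has a unique extension to $K$, and $v(K^\times)=v(M^\times)$.
Hence $v(\sigma x)=v(x)$ for every $M$-embedding $\sigma\colon K\to\bar F$, and $N$ and $\Tr$ reduce to the norm and trace of $K_v/M_v$.

We call $x\in K^\times$ \emph{irrational at $v$} if $x=cu$, where $c\in M^\times$ and $u$ is a unit with $\bar u\notin M_v$.
In this case $\bar u$ has degree $e$ over $M_v$, so $v$ is inert and
\begin{equation}\label{eq:orthogonal}
v\Bigl(\sum_{i=0}^{e-1}c_ix^i\Bigr)=\min_i v(c_ix^i)\qquad(c_i\in M).
\end{equation}
Suppose that $v$ is inert.
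The elements of $K^\times$ which are not irrational at $v$ form a group, and we call them \emph{rational at $v$}.
As $K_v/M_v$ is separable,
\begin{equation}\label{eq:rational}
x\text{ is rational at }v\iff v(\sigma x-x)>v(x)\text{ for all }\sigma.
\end{equation}
In particular, if $\ell\nmid e$, then every $x\in K\setminus M$ with $x^e\in M$ is irrational at every inert valuation.

Put $Y=K^\times\xi$. This set is stable under $y\mapsto y^q$.
For $y=\alpha\xi\in Y$ let
\[
\calV(y)=\{v\mid v(y)=0\text{ and }\alpha\text{ is irrational at }v\}.
\]
It is empty if $\alpha\in M$, and contains the trivial valuation otherwise.

For the rest of this section fix $y=\alpha\xi$ with $\alpha\in K\setminus M$.
Write
\[
y^q=\beta\xi,\qquad \beta=a\alpha^q,\qquad a=\xi^{q-1}\in M^\times.
\]
As $M$ is perfect, $\beta\notin M$.
So the minimal polynomials $f$ of $\alpha$ and $g$ of $\beta$ over $M$ both have degree $e$.
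Put $\rho=g/f$.

For $c\in M^\times$ we may replace $(\alpha,\beta,\xi)$ by $(\alpha/c,\beta/c,c\xi)$.
This preserves the setup, the element $y$, the set $\calV(y)$, and the set $\rho(M)$.
If $v(\xi)\in v(M^\times)$, for instance if $v\in\calV(y)$, we can make $\xi$ a $v$-unit in this way.
We call this \emph{normalizing at $v$}.

\begin{lem}\label{lem:nondegenerate}
\begin{enumerate}
\item[(a)] If $v\in\calV(y)$, then $\bar y\notin k$. After normalizing at $v$, the polynomials $\bar f,\bar g$ are irreducible over $M_v$ and distinct.
\item[(b)] There is $u\in K$ which is an irrational unit at every $v\in\calV(y)$. If $e=p$, it can be chosen with $u^p\in M$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Normalize at $v$, and suppose that $\bar y\in k$.
Then $\bar\xi=\bar y/\bar\alpha$ has degree $e$ over $M_v$.
By Kummer theory this degree is the order of $\bar\xi$ modulo $M_v^\times$, which is a power of $p$.
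Hence $e=p$ and $\bar\xi^p\in M_v$.
But $\xi^{pj}$ is irrational at $v$, by \eqref{eq:setup} and \eqref{eq:rational}, a contradiction.

Since $M_v$ is perfect, $\bar\beta\notin M_v$, so $\bar f$ and $\bar g$ are irreducible.
If they were equal, the finite set $\{r\bar\xi\mid\bar f(r)=0\}$ would be stable under $q$-th powers, and $\bar y$ would lie in $k$.

(b) On $\calV(y)$ we have $v(\xi)=-v(\alpha)$ and $v(N\alpha)=ev(\alpha)$.
If $e<p$, choose integers $i,i'$ with $ei+ni'=1$ and take $u=\alpha N(\alpha)^{-i}\xi^{ni'}$.
If $e=p$, take $u=\xi^{pj}N(\alpha)^j$.
\end{proof}

\begin{lem}\label{lem:detect}
If $v(\rho(t))=0$ for all $t\in M$, then $v\in\calV(y)$.
\end{lem}

\begin{proof}
Let $\alpha_1,\dots,\alpha_e$ be the roots of $f$ and put $y_i=\alpha_i\xi$. Then
\[
\rho(t)=\prod_{i=1}^e\frac{t\xi-y_i^q}{t\xi-y_i}.
\]
Taking $t=0$ gives $\sum_iv(y_i)=0$.
Suppose that not all $v(y_i)$ are zero.
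Their minimum, say $v(y_1)$, is then negative and is attained $d<e$ times.
The $d$-th elementary symmetric function of the $\alpha_i$ has value $dv(\alpha_1)$, so $v(\alpha_1)=v(t)$ for some $t\in M^\times$.
After multiplying $t$ by a suitable element of $k^\times$, we have
\[
v(t\xi-y_i^q)=\min(v(y_1),qv(y_i))\le v(y_1)\le v(t\xi-y_i)
\]
for all $i$, with strict inequality for $i=1$.
Then $v(\rho(t))<0$, a contradiction.
Thus all the $y_i$ are units.

Next, $v(\xi)\in v(M^\times)$.
If $e<p$, this holds because $ev(\xi)=-v(N\alpha)$ and $nv(\xi)$ both lie in $v(M^\times)$.
If $e=p$, then $K$ is generated by the unit $\xi^{pj}N(\alpha)^j$, whose $p$-th power lies in $M$.
So $K/M$ is unramified at $v$, and $v(\xi)=-v(\alpha)\in v(M^\times)$.
We may therefore normalize at $v$.

Let $O$ be the valuation ring of $v|_M$, and let $\Sigma=\{v(f(t))\mid t\in O\}$.
The elements of $\Sigma$ are nonnegative.
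By hypothesis $v(f(t))=v(g(t))$ for all $t$.
Since $g(at^q)=a^ef(t)^q$, it follows that $q\Sigma\subseteq\Sigma$.
The resultant $R$ of $f$ and $g$ lies in the ideal $(f,g)$ of $O[X]$, so $v(R)$ is an upper bound for $\Sigma$.

Let $\Delta$ be the convex subgroup generated by $\Sigma$, and let $v'$ be the coarsening of $v$ obtained by dividing its value group by $\Delta$.
Take $t\in M$ with $v'(t)\ge0$.
Either $t\in O$, or else $v(f(t))=ev(t)\in\Delta$.
In both cases $v'(f(t))=0$.
Thus the reduction of $f$ has no root in $M_{v'}$, and so $v'\in\calV(y)$.
By Lemma~\ref{lem:nondegenerate}(a), $v'(R)=0$.
Hence $v(R)\le rs$ for some $s\in\Sigma$ and some positive integer $r$.
But $q^is\le v(R)$ for all $i$, so $s=0$.
Therefore $v(R)=0$, $\Sigma=\{0\}$, and $v=v'$.
\end{proof}

\section{Transvections and units}\label{sec:units}

We keep $y,\alpha,\beta,f,g,\rho$ as above.
Let $\mu\colon K^\times\to\dbZ_p$ be a homomorphism such that
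\begin{equation}\label{eq:mu}
\mu(\alpha-t)=\mu(\beta-t)\qquad\text{for all }t\in M.
\end{equation}
Then $\mu(P(\alpha))=\mu(P(\beta))$ for every nonzero $P\in M[X]$ of degree less than $e$, since $P$ splits.
We will show that $\mu(x)$ depends only on the values $v(x)$ for $v\in\calV(y)$.

Let $\Gamma$ be the group of $M$-linear automorphisms $T$ of $K$ with $\mu\circ T=\mu$ on $K^\times$.
It is normalized by the multiplications by elements of $K^\times$.
Let $\lambda\colon K\to M$ be the coefficient of $\alpha^{e-1}$ in the basis $1,\alpha,\dots,\alpha^{e-1}$.
For $t\in M$ and $\deg P<e$, the polynomial $\bigl(P-\frac{P(t)}{f(t)}f\bigr)/(t-X)$ represents $P(\alpha)/(t-\alpha)$, so
\begin{equation}\label{eq:lambda}
\lambda\Bigl(\frac{P(\alpha)}{t-\alpha}\Bigr)=\frac{P(t)}{f(t)}.
\end{equation}
For $u\in K$ put $T_u(x)=x+\lambda(x)u$. Then
\begin{equation}\label{eq:compose}
T_uT_{u'}=T_{u+u'+\lambda(u')u}.
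\end{equation}
Define
\[
W=\{w\in\Ker(\lambda)\mid T_w\in\Gamma\},\qquad S=\{s\in M\mid sW\subseteq W\}.
\]
Then $W$ is an additive group and $S$ is a subring of $M$.
Normalizing by $c\in M^\times$ multiplies $\lambda$ by $c^{e-1}$ and $W$ by $c^{1-e}$.
It does not affect \eqref{eq:mu}, $\Gamma$ or $S$.

\begin{lem}\label{lem:multipliers}
For $t\in M$ put $u_t=g(\alpha)/(t-\alpha)$.
\begin{enumerate}
\item[(a)] For $t,t'\in M$ one has $\rho(t)\in S^\times$ and $\lambda(u_{t'})u_t-\lambda(u_t)u_{t'}\in W$.
\item[(b)] For $s\in S$, $w\in W$ and $b\in K^\times$ one has $(s^2-s)\lambda(bw)\lambda(w/b)\in S$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By \eqref{eq:lambda} with $P=g-f$, we have $1+\lambda(u_t)=\rho(t)\neq0$, so $T_{u_t}$ is invertible.
Let $x=P(\alpha)\neq0$ with $\deg P<e$.
The polynomial $P_1=(X-t)P-\lambda(x)g$ has degree less than $e$, and
\[
P_1(\alpha)=(\alpha-t)T_{u_t}(x),\qquad P_1(\beta)=(\beta-t)P(\beta).
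\]
Hence $\mu(T_{u_t}(x))=\mu(P(\beta))=\mu(x)$, that is, $T_{u_t}\in\Gamma$.
By \eqref{eq:compose}, for $w\in\Ker(\lambda)$,
\[
T_{u_t}^{-1}T_wT_{u_t}=T_{\rho(t)w},\qquad
T_{u_t}T_{u_{t'}}=T_{u_{t'}}T_{u_t}\,T_{\lambda(u_{t'})u_t-\lambda(u_t)u_{t'}}.
\]
Both assertions follow.

(b) If $b\in K^\times$ and $\lambda(bu)=0$, the map $x\mapsto x+\lambda(bx)u$ is conjugate to $T_{bu}$ under multiplication by $b$.
So it lies in $\Gamma$ if and only if $bu\in W$.
For $w'\in W$, the map $U(x)=x+\lambda(bx)w'/b$ therefore lies in $\Gamma$.
So does $UT_wU^{-1}$, which is
\[
x\longmapsto x+\lambda\bigl((1-\lambda(w'/b)b)x\bigr)\,\bigl(w+\lambda(bw)w'/b\bigr).
\]
It follows that $(1-\lambda(w'/b)b)(w+\lambda(bw)w'/b)\in W$.
Subtracting $w$, we obtain
\[
H(w'):=\Lambda(w')-\lambda(bw)\lambda(w'/b)w'\in W,
\]
where $\Lambda(w')=\lambda(bw)w'/b-\lambda(w'/b)bw$ is $M$-linear in $w'$.
Forming $H(w)+H(w')-H(w+w')$ and $sH(w')-H(sw')$, we find that $W$ contains
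\[
\lambda(bw)\lambda(w/b)w'+\lambda(bw)\lambda(w'/b)w
\quad\text{and}\quad
(s^2-s)\lambda(bw)\lambda(w'/b)w'.
\]
In the second expression replace $(b,w,w')$ by $(b^{-1},w',w)$, and subtract the result from $s^2-s$ times the first.
This gives $(s^2-s)\lambda(bw)\lambda(w/b)w'\in W$ for every $w'\in W$.
\end{proof}

\begin{lem}\label{lem:local}
For every maximal ideal $\grp$ of $S$ there is $v\in\calV(y)$ such that $S_\grp$ is the valuation ring $O$ of $v|_M$.
After normalizing at $v$, the localization $W_\grp$ contains $O[\alpha]\cap\Ker(\lambda)$.
\end{lem}

\begin{proof}
Choose a valuation $v$ whose ring dominates $S_\grp$.
By Lemmas~\ref{lem:multipliers}(a) and \ref{lem:detect}, $v\in\calV(y)$.
Normalize at $v$.
By Lemma~\ref{lem:nondegenerate}(a), $g(\alpha)$ is a unit, and so are $f(t)$ and $g(t)$ for all $t\in O$.
The nonconstant function $\bar g/\bar f$ takes infinitely many values on $M_v$, and they all lie in $S/\grp$.
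So $S/\grp$ is infinite, and we can fix $s\in S$ with $s^2-s\notin\grp$.

The elements $u_t$ with $t\in O$ lie in $O[\alpha]$, which is the valuation ring of $v|_K$.
Their residues span $K_v$ over $M_v$, because any $e$ distinct elements $1/(\bar t-\bar\alpha)$ are linearly independent.
Let $W_0\subseteq W$ be the $S$-module generated by the elements $\lambda(u_{t'})u_t-\lambda(u_t)u_{t'}$ with $t,t'\in O$.
Its residues span $\Ker(\bar\lambda)$ over $M_v$.

Each $w\in W_0$ has the form $P(\alpha)$ with $P\in O[X]$ and $\deg P\le e-2$.
Let $P_\infty$ be the coefficient of $X^{e-2}$ in $P$.
Apply Lemma~\ref{lem:multipliers}(b) with $b=t-\alpha$ and with $b=(t-\alpha)/\alpha$.
Using \eqref{eq:lambda}, we get
\begin{equation}\label{eq:two elements}
P_\infty\frac{P(t)}{f(t)}\in S_\grp,\qquad t^2\,\frac{P(0)}{f(0)}\,\frac{P(t)}{f(t)}\in S_\grp\qquad(t\in M).
\end{equation}

Now fix $t\in O$.
A vector space over the infinite field $S/\grp$ is not a union of four proper subspaces.
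So we can choose $w\in W_0$ such that $P_\infty$, $P(0)$, $P(1)$ and $P(t)$ are $v$-units.
Put $c=P(0)/(f(0)P_\infty)$.
An element of $S_\grp$ which is a $v$-unit is invertible in $S_\grp$.
Thus \eqref{eq:two elements}, at $t$ and at $1$, gives $ct^2\in S_\grp$ and $c\in S_\grp^\times$.
Hence $S_\grp$ contains every square in $O$.
If $\ell=2$, every element of $O$ is a square, and if $\ell\neq2$, we have $2t=(t+1)^2-t^2-1$.
Therefore $S_\grp=O$.
The last assertion now follows from Nakayama's lemma.
\end{proof}

\begin{prop}\label{prop:units}
If $x\in K^\times$ is a unit at every $v\in\calV(y)$, then $\mu(x)=0$.
\end{prop}

\begin{proof}
We first prove the following statement for $h\in K^\times$.
\begin{equation}\label{eq:one plus}
\text{If $h$ is integral and irrational at all $v\in\calV(y)$, then $\mu(1+h)=0$.}
\end{equation}
The $S$-module $\lambda(W/h)$ is not affected by normalization.
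Let $\grp,v,O$ be as in Lemma~\ref{lem:local}, and normalize at $v$.
By \eqref{eq:orthogonal} there is an $O$-linear form on $O[\alpha]$ taking $1$ to $1$ and $h$ to $0$.
The pairing $(b,b')\mapsto\lambda(bb')$ on $O[\alpha]$ is perfect, so this form is $b'\mapsto\lambda(bb')$ for some $b\in O[\alpha]$.
Then $bh\in W_\grp$ and $\lambda(b)=1$, so $1\in\lambda(W/h)_\grp$.
As $\grp$ is arbitrary, there is $w\in W$ with $\lambda(w/h)=1$.
Now $T_w(w/h)=(1+h)w/h$, and \eqref{eq:one plus} follows.

Let $u$ be as in Lemma~\ref{lem:nondegenerate}(b).
If $x\in M$, then \eqref{eq:one plus} applies to $xu-1$ and to $u-1$, so $\mu(x)=0$.
In general we may therefore replace $x$ by $x^e/N(x)$, and assume that $N(x)=1$ and $x\notin M$.

Write $x=x_0+x_1$, where $x_0\in M$ and $x_1\in Mu+\dots+Mu^{e-1}$.
By \eqref{eq:orthogonal}, at every $v\in\calV(y)$ the element $x_1$ is irrational and $\min(v(x_0),v(x_1))=0$.
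Hence
\[
c=N\bigl(x_0+N(x_1)^2u\bigr)\in M
\]
is a unit on $\calV(y)$, so $\mu(c)=0$.
We claim that $x^e-c$ is irrational at every $v\in\calV(y)$.

Suppose that $v(x_1)=0$, so $\bar x\notin M_v$.
If $\bar x^e$ were in $M_v$, taking norms would give $\bar x^{e^2}=1$, whence $\bar x\in k$.
So $\bar x^e\notin M_v$, as required.
Suppose next that $v(x_1)>0$, and write $e=\ell^re'$ with $\ell\nmid e'$.
Since $v(c-x_0^e)\ge2e\,v(x_1)$, we have
\[
x^e-c=e'x_0^{e-\ell^r}x_1^{\ell^r}(1+\epsilon),\qquad v(\epsilon)>0.
\]
This is irrational at $v$, because $x_1$ is irrational and $M_v$ is perfect.

Finally, \eqref{eq:one plus} with $h=x^e/c-1$ gives $e\mu(x)=\mu(c)=0$.
\end{proof}

\section{Frobenius families}\label{sec:families}

The following definition records the properties of the maps $x\mapsto z(x,1-y)$ that we need.

\begin{defin}\label{def:family}
A \emph{Frobenius family} is a family of homomorphisms $\psi_y\colon K^\times\to\dbZ_p$, indexed by $y\in Y$, such that:
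\begin{enumerate}
\item[(a)] $\psi_y(F^\times)=0$ and $\psi_y(y^{q-1})=0$;
\item[(b)] $\psi_y=0$ for $y\in M^\times\xi$;
\item[(c)] if $y,y'\in Y$, $y'\neq y,y^q$, and $m=(y'-y)/(y'-y^q)$, then
\[
q\,\psi_y(m)=\psi_{y'}\bigl(m(1-y/y')^{q-1}\bigr).
\]
\end{enumerate}
\end{defin}

Fix such a family.
We will prove that it is zero under either of the following assumptions:
\begin{enumerate}
\item[(I)] $e$ is a prime different from $\ell$, and $K=M(\kappa)$ with $\kappa^e\in M$;
\item[(II)] $M^\times=(M^\times)^e$.
\end{enumerate}

Let $y\in Y\setminus M\xi$.
Then $\mu=\psi_y$ satisfies \eqref{eq:mu}.
For $t=0$ this follows from (a), and for $t\neq0$ from (b) and (c) with $y'=t\xi$.
By Proposition~\ref{prop:units} and (b), for every $y\in Y$ the number $\psi_y(x)$ depends only on the values $v(x)$ with $v\in\calV(y)$.

For $x\in K^\times$ let $(x)$ be the function $v\mapsto v(Nx)/e$ on the set of all valuations.
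Its value at $v$ is $v(x)$ if $x\in M$ or if $v$ is inert.
Let $\calD$ be the smallest $\dbQ$-vector space of functions which contains all the $(x)$ and is closed under pointwise minima.
For $\grd\in\calD$ we write $\grd^-=\min(0,\grd)$.

Call a set $\calU$ of valuations \emph{affine} if some $u\in K$ is an irrational unit at every $v\in\calU$.
By \eqref{eq:orthogonal}, we then have $(x)^-=(1+xu)$ on $\calU$ for all $x\in M^\times$.
Hence for every $\grd\in\calD$ there are a positive integer $r$ and $x\in M^\times$ such that $r\grd=(x)$ on $\calU$.
By Lemma~\ref{lem:nondegenerate}(b), this applies to $\calU=\calV(y)$, and we put $\psi_y(\grd)=\psi_y(x)/r$.
This gives a well-defined $\dbQ$-linear map $\psi_y\colon\calD\to\dbQ_p$.
It factors through restriction to $\calV(y)$, and it takes $(x)$ to $\psi_y(x)$ for all $x\in K^\times$.

\begin{lem}\label{lem:move}
Let $y\in Y\setminus M\xi$, put $\eta=y^{q-1}\in K$, and let $m\in K\setminus\{0,1,\eta^{-1}\}$. Put
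\begin{equation}\label{eq:move}
y'=y\,\frac{1-m\eta}{1-m}\in Y.
\end{equation}
Let $\grd\in\calD$, and suppose that
\begin{equation}\label{eq:divisor of m}
v(m)=\grd(v)+(q-1)\grd^-(v)-\min(0,v(\eta))
\end{equation}
for all $v\in\calV(y)\cup\calV(y')$. Then
\[
\psi_y(\grd)+(q-1)\psi_y(\grd^-)=\psi_{y'}(\grd).
\]
\end{lem}

\begin{proof}
Lemma~\ref{lem:nondegenerate}(a), for the trivial valuation, shows that $\eta\notin k$.
It follows that $y'\neq y,y^q$ and $m=(y'-y)/(y'-y^q)$.
As $\eta$ is a unit on $\calV(y)$, the left side of the assertion is $\psi_y(m)$.
By Definition~\ref{def:family}(c), it suffices to show that $m(1-y/y')^{q-1}$ has value $q\grd(v)$ at every $v\in\calV(y')$.
Put $A=v(y'-y)$ and $B=v(y'-y^q)$.
Then $v(m)=A-B$, and the value in question is $qA-B$.

If $v(y)<0$, then $A=v(y)$ and $B=qv(y)$.
So $v(m)=-v(\eta)$, and \eqref{eq:divisor of m} gives $\grd(v)=0=qA-B$.

If $v(y)\ge0$, then $A,B\ge0$.
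They are not both positive, since otherwise $\bar y'=\bar y=\bar y^q$ would lie in $k$, contrary to Lemma~\ref{lem:nondegenerate}(a).
Now \eqref{eq:divisor of m} gives $A=\max(0,\grd(v))$ and $B=-q\grd^-(v)$, so $qA-B=q\grd(v)$.
\end{proof}

To apply this lemma we must control $\calV(y')$, which depends on $m$.
The next two lemmas do this in cases (I) and (II).
In case (I) put
\[
\Omega=\{w\in K\setminus M\mid w^e\in M\}.
\]

\begin{lem}\label{lem:case I}
Assume {\rm(I)}. Let $y\in Y\setminus M\xi$, $w\in\Omega$ and $\grd=e\cdot(w)$.
Then there is $m$ as in Lemma~\ref{lem:move} for which $\calV(y')\subseteq\calV(y)$.
\end{lem}

\begin{proof}
Let $m=\omega N(w(1+w)^{q-1})\in M$, where $\omega\in k^\times$ is chosen so that $m\neq1,\eta^{-1}$.
At an inert valuation $w$ is irrational, so $v(m)=\grd(v)+(q-1)\grd^-(v)$.
Thus \eqref{eq:divisor of m} holds on $\calV(y)$, and it remains to prove the inclusion.

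Let $v\in\calV(y')$.
We claim that neither $m$ nor $m\eta$ is a unit with residue $1$.
As $N(w)=\pm w^e$ and $ne^2\mid q-1$, each of them has the form $(w\gamma^e)^e$ with $\gamma\in K^\times$.
If its residue is $1$, then $w\gamma^e$ is a unit with residue in $k$.
Choose $c\in M^\times$ with $v(c)=v(\gamma)$.
Then $w_0=c^ew\in\Omega$ is a unit whose residue is an $e$-th power in $K_v$.
Its norm $\pm\bar w_0^e$ is therefore an $e$-th power in $M_v$, so $\bar w_0\in M_v$.
This contradicts the irrationality of $w_0$ and proves the claim.

Consequently
\[
0=v(y')=v(y)+\min\bigl(0,v(m)+(q-1)v(y)\bigr)-\min(0,v(m)).
\]
For fixed $v(m)$, the right side is a strictly increasing function of $v(y)$ which vanishes at $0$. So $v(y)=0$.
As $v\in\calV(y')$, we may normalize at $v$. With $y=\alpha\xi$ we have
\[
\frac{y'}{\xi}=\frac1{1-m}\,\alpha-\frac m{1-m}\,\xi^{q-1}\alpha^q.
\]
By the claim, both coefficients are integral elements of $M$.
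The left side has residue outside $M_v$, hence so does $\alpha$.
Thus $v\in\calV(y)$.
\end{proof}

\begin{lem}\label{lem:case II}
Assume {\rm(II)}. Let $y\in Y\setminus M\xi$ and $\grd\in\calD$.
After replacing $\grd$ by a positive integer multiple, there is $m$ as in Lemma~\ref{lem:move}.
\end{lem}

\begin{proof}
Write $y=\alpha\xi$, fix $\omega\in k\setminus\{0,1\}$, and put $h=1-\omega\eta$.
Let $\calU$ be the set of valuations at which at least one of the nonzero elements $\alpha$, $1-\eta$, $h$ is irrational.
It contains $\calV(y)$.

\emph{Step 1: $\calU$ is affine.}
By (II), every element of $K^\times$ has an $M^\times$-multiple of norm $1$, which is a unit at all inert valuations.
If $\ell\nmid e$, an element of trace $0$ and norm $1$ is an irrational unit at all inert valuations, and we are done.

Let $\ell\mid e$.
At an inert valuation, an integral element whose trace is a unit is then an irrational unit.
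Scale $\alpha,1-\eta,h$ to have norm $1$, and let $b_1,\dots,b_r$ be the powers of the resulting three elements with exponents $0,\dots,e-1$.
Put $s_i=\Tr(b_i)$.
At each $v\in\calU$ the $\bar b_i$ span the separable extension $K_v/M_v$, so some $s_i$ is a unit.
Let $R$ be the ring of elements of $M$ which are integral on $\calU$, and define
\[
d_0=0,\qquad d_i=N(d_{i-1}+s_ib_i)\in Rd_{i-1}+Rs_i.
\]
If $s_i$ is a unit at $v\in\calU$, then $b_i$ is irrational at $v$, so $d_i$ is a unit.
Otherwise $\bar d_i=\bar d_{i-1}^{\,e}$.
Hence $d_r\in R^\times$, and $\sum_i a_is_i=1$ for some $a_i\in R$.
The element $\sum_ia_ib_i$ is integral on $\calU$ and has trace $1$, as required.

\emph{Step 2: choice of $m$.}
Consider the group of restrictions to $\calU$ of the functions $(x)$ with $x\in M^\times$.
By (II) it contains the restriction of $(x)$ for every $x\in K^\times$.
By Step 1 it is therefore closed under minima, and it contains a positive multiple of $\grd$, which we take as our new $\grd$.
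So there is $m_0\in M^\times$ such that $m=m_0/h$ satisfies \eqref{eq:divisor of m} on $\calU$.
Multiplying $m_0$ by an element of $k^\times$, we may assume that $m\neq1,\eta^{-1}$.

\emph{Step 3: $\calV(y')\subseteq\calU$.}
Suppose that $v\in\calV(y')\setminus\calU$.
We have $y'=yA/B$, where $A=h-m_0\eta$ and $B=h-m_0$.
In particular $v(B)=v(A)+v(y)$.
Put $D=m_0(1-\omega-m_0)$.
One checks that
\begin{equation}\label{eq:ABD}
\begin{gathered}
A-\eta B=h(1-\eta),\qquad A-B=m_0(1-\eta),\\
D=(h-B)\bigl(B-\omega(1-\eta)\bigr).
\end{gathered}
\end{equation}
Let $\sigma$ be an $M$-embedding of $K$, and put $\delta=v(\sigma\eta-\eta)$.
The elements $\eta=\xi^{q-1}\alpha^{q-1}$, $1-\eta$ and $h$ are rational at $v$, so by \eqref{eq:rational},
\[
\delta>\max\bigl(v(\eta),v(1-\eta),v(h)\bigr).
\]
Using \eqref{eq:ABD}, we verify that
\begin{equation}\label{eq:estimate}
\delta+v(D)>v(A)+v(B).
\end{equation}
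\begin{itemize}
\item If $v(y)>0$, then $v(\eta B)>v(A)$, so $v(A)=0$ and $v(B)=v(y)$.
Hence $m_0=h-B$ is a unit, $v(D)\ge0$, and $\delta>v(\eta)\ge v(A)+v(B)$.
\item If $v(y)<0$, then $v(\eta B)<v(B)<v(A)$.
So $v(B)=v(\eta)$, $v(m_0)=0$, and $v(A)=v(\eta)-v(y)\le0$.
Again $v(D)\ge0$ and $\delta>v(\eta)\ge v(A)+v(B)$.
\item If $v(y)=0$, then $h$ and $1-\eta$ are integral and at least one is a unit.
So $\delta>0$ and $v(A)=v(B)\le v(h(1-\eta))<\delta$.
If $v(B)\ge0$, then $v(D)\ge v(B)$, and if $v(B)<0$, then $v(D)=2v(B)$.
\end{itemize}
Thus \eqref{eq:estimate} holds in all cases.
Since $A\sigma(B)-B\sigma(A)=(\sigma\eta-\eta)D$, it follows from \eqref{eq:rational} that $A/B$ is rational at $v$.
So $y'/\xi=\alpha A/B$ is rational at $v$, contrary to $v\in\calV(y')$.
\end{proof}

\begin{prop}\label{prop:vanishing}
Under {\rm(I)} or {\rm(II)}, every Frobenius family is zero.
\end{prop}

\begin{proof}
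Fix $y_0\in Y\setminus M\xi$.
In case (I) let $\calY=\{y\in Y\mid\calV(y)\subseteq\calV(y_0)\}$, and in case (II) let $\calY=Y$.
For $\grd\in\calD$ put
\[
\|\grd\|=\sup_{y\in\calY}|\psi_y(\grd)|_p\in[0,\infty].
\]
This satisfies the ultrametric inequality, and $\|r\grd\|=|r|_p\|\grd\|$ for $r\in\dbQ^\times$.
Also $\|(x)\|\le1$ for $x\in K^\times$, and $\|(x)\|=0$ for $x\in F^\times$.
We first show that there is a constant $C\ge1$ with
\begin{equation}\label{eq:Lipschitz}
\|\grd^-\|\le C\|\grd\|\qquad\text{for all }\grd\in\calD.
\end{equation}
Let $C_0=|q-1|_p^{-1}$.
In case (II), Lemmas~\ref{lem:move} and \ref{lem:case II} give \eqref{eq:Lipschitz} with $C=C_0$.

In case (I), Lemmas~\ref{lem:move} and \ref{lem:case I} give $\|(w)^-\|\le C_0\|(w)\|$ for $w\in\Omega$.
Here $\|\grd\|$ depends only on the restriction of $\grd$ to $\calV(y_0)$, so we work on this set.
It suffices to treat $\grd=(x)$ with $x\in M^\times$.
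Take $u$ as in Lemma~\ref{lem:nondegenerate}(b) for $y_0$, and write $u=\sum_{i=0}^{e-1}c_i\kappa^i$ with $c_i\in M$.
Let $w_1,\dots,w_s\in\Omega$ be the nonzero terms with $i\ge1$.
By \eqref{eq:orthogonal}, $\min_i(w_i)=0$.
Given $\epsilon>0$, we can also arrange that $\|(w_i)\|\le\epsilon$ for all $i$.
Indeed, if $e\neq p$, replace the $w_i$ by their $p^r$-th powers for large $r$.
If $e=p$, then $s=1$ and $w_1=u$, so $(w_1)=0$.

Define $x_0=1$ and $x_i=N(x_{i-1}+x^{e^{i-1}}w_i)\in M^\times$ for $1\le i\le s$.
Then
\[
(x_i)=e\,(x_{i-1})+e\,(w_i')^-,\qquad\text{where }w_i'=x^{e^{i-1}}w_i/x_{i-1}\in\Omega.
\]
Hence $\|(x_i)\|\le C_0\max(\|(x_{i-1})\|,\|(x)\|,\epsilon)$.
Moreover, by induction,
\[
e^{-s}(x_s)=\min\Bigl(0,\ (x)+\min_ie^{1-i}(w_i)\Bigr)=(x)^-.
\]
Letting $\epsilon\to0$, we get \eqref{eq:Lipschitz} with $C=(C_0/|e|_p)^s$.

In both cases \eqref{eq:Lipschitz} implies that
\begin{equation}\label{eq:min}
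\|\min(\grd,\grd')\|\le C\max(\|\grd\|,\|\grd'\|).
\end{equation}
Thus $\|\cdot\|$ is finite on $\calD$, and the subspace $\calD_0=\{\grd\mid\|\grd\|=0\}$ is closed under minima and maxima.

Now let $x\in M^\times$.
It satisfies a nontrivial equation $\sum_i a_ix^i=0$ with $a_i\in F$.
At each valuation, two nonzero terms of this equation have the same value.
So at each valuation, $(x)$ agrees with one of the finitely many functions $\frac1{i'-i}(a_i/a_{i'})\in\calD_0$.
Sorting these pointwise by means of minima and maxima, we obtain $\grd_1\le\dots\le\grd_d$ in $\calD_0$ with the same property.
Put
\[
\gre_i=\min((x),\grd_{i+1})-\min((x),\grd_i)\qquad(1\le i<d).
\]
Then $(x)=\grd_1+\sum_i\gre_i$, and at each valuation $\gre_i$ equals either $0$ or $\grd_{i+1}-\grd_i$.
Hence
\[
\gre_i=\min(\grd_{i+1}-\grd_i,\ p^r\gre_i)\qquad\text{for all }r\ge0.
\]
By \eqref{eq:min}, $\|\gre_i\|\le Cp^{-r}\|\gre_i\|$ for all $r$, so $\gre_i\in\calD_0$.
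Therefore $(x)\in\calD_0$.
For $x\in K^\times$ we get $(x)=\frac1e(Nx)\in\calD_0$, and so $\psi_{y_0}(x)=0$.
\end{proof}

\section{Symbols on abelian extensions}\label{sec:abelian}

\begin{thm}\label{thm:cyclic}
Let $F$ be a field containing $\bar\dbF_\ell$, and let $L/F$ be a cyclic extension of $p$-power degree.
If $z$ is a symbol on $L$ with $z(F^\times,L^\times)=0$, then $z=0$.
\end{thm}

\begin{proof}
The formula $z(x,x')=\ell^{-2i}z(x^{\ell^i},(x')^{\ell^i})$ extends $z$ to the perfect closure of $L$, so we may assume that $F$ is perfect.
We use induction on $n=[L:F]$, the case $n=1$ being trivial.
Let $n>1$, and write $L=F(\xi)$ with $\xi^n\in F$.

Consider the pairs $(M,z_M)$, where $F\subseteq M\subseteq\bar F$, $\xi\notin M$, and $z_M$ is a symbol on $M(\xi)$ which extends $z$ and satisfies:
\begin{enumerate}
\item[(i)] $z_M(F^\times,M(\xi)^\times)=0$;
\item[(ii)] the restriction of $z_M$ to $M(\xi^p)$ is zero;
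\item[(iii)] $z_M(x,1-t\xi^r)=0$ for all $x,t\in M^\times$ and all integers $r$ prime to $p$.
\end{enumerate}
By the induction hypothesis, $(F,z)$ is such a pair.
By Zorn's lemma there is a pair which is maximal with respect to extension, and we denote it by $(M,z)$.
The extension $M(\xi)/M$ is cyclic of $p$-power degree $n'\ge p$.
So the least degree $e$ of a nontrivial finite extension of $M$ is at most $p$.

\emph{Step 1: $e=p$.}
Suppose that $e<p$.
If $M^\times=(M^\times)^e$, let $K$ be any extension of $M$ of degree $e$.
Otherwise $M^\times\neq(M^\times)^d$ for some prime $d\mid e$, and $d\ne\ell$ since $M$ is perfect.
Then $M$ has a Kummer extension $K$ of degree $d$, and necessarily $d=e$.
Thus (II) or (I) holds.

As $e$ is prime to $p$, the fields $K$ and $M(\xi)$ are linearly disjoint over $M$, and
\[
z'=e^{-1}z\circ\Cor_{K(\xi)/M(\xi)}
\]
is a symbol on $K(\xi)$ extending $z$.
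By the properties of the transfer, it satisfies (i) and (ii) over $K$.
Fix $r$ prime to $p$, and use the setup of \S\ref{sec:valuations} with $\xi^r$ in place of $\xi$.
The maps $\psi_y(x)=z'(x,1-y)$, for $y\in K^\times\xi^r$, form a Frobenius family.
Indeed, condition (a) of Definition~\ref{def:family} follows from (i) and the relation $z'(y,1-y)=0$.
Condition (b) holds because $z'(x,1-t\xi^r)=e^{-1}z(Nx,1-t\xi^r)=0$ for $t\in M^\times$.
Condition (c) is Lemma~\ref{lem:identities}(b).
By Proposition~\ref{prop:vanishing}, $(K,z')$ satisfies (iii), contrary to maximality.

\emph{Step 2: $n'=p$.}
Suppose that $n'\ge p^2$.
Put $\kappa=\xi^{n'/p}$ and $K=M(\kappa)\subseteq M(\xi^p)$.
Then (I) holds.
For $r$ prime to $p$, condition \eqref{eq:setup} holds for $\xi^r$, with $j=n'/p^2$.
For $\alpha,x\in K^\times$ define
\[
\psi_{\alpha\xi^r}(x)=\sum_{\sigma\in\Gal(K/M)}z\bigl(\sigma x,\,1-\sigma(\alpha)\xi^r\bigr).
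\]
For each fixed $r$ this is a Frobenius family.
Conditions (a) and (c) hold term by term, because $\xi^{r(q-1)}\in M$, and (b) follows from (iii).
By Proposition~\ref{prop:vanishing}, all these sums vanish.

For $0\le i<p$, the element $\xi^r\kappa^i$ is again a power of $\xi$ with exponent prime to $p$.
Replacing $(\alpha,\xi^r)$ by $(\alpha\kappa^{-i},\xi^r\kappa^i)$, we obtain
\[
\sum_\sigma z\bigl(\sigma x,\,1-\zeta_\sigma^{-i}\sigma(\alpha)\xi^r\bigr)=0,\qquad\text{where }\zeta_\sigma=\sigma(\kappa)/\kappa.
\]
Add these $p$ equations.
Each $\sigma\neq1$ contributes $z(\sigma x,1-\sigma(\alpha)^p\xi^{pr})$, which is zero by (ii).
What remains is $p\,z(x,1-\alpha\xi^r)=0$.
Hence $(K,z)$ satisfies (iii).
It also satisfies (i) and (ii), and $\xi\notin K$, contrary to maximality.

\emph{Step 3.}
We now have $[M(\xi):M]=p$, and all polynomials over $M$ of degree less than $p$ split.
So $M(\xi)^\times$ is generated by $M^\times$, $\xi$, and the elements $1-t\xi$ with $t\in M^\times$.
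By (i), $n\,z(\xi,\cdot)=z(\xi^n,\cdot)=0$, so $z(\xi,\cdot)=0$.
Together with (ii) and (iii), this gives $z(M^\times,M(\xi)^\times)=0$.
Finally, $z(1-t\xi,1-t'\xi)=0$, by Lemma~\ref{lem:identities}(a) if $t\ne t'$, and because $z$ is alternating if $t=t'$.
Thus $z$ vanishes on $M(\xi)$, and in particular on $L$.
\end{proof}

\begin{cor}\label{cor:abelian}
Theorem~\ref{thm:cyclic} holds for every abelian pro-$p$ extension $L/F$.
\end{cor}

\begin{proof}
We may assume that $A=\Gal(L/F)$ is finite.
For a subgroup $H\le A$ put $\nu_H=\sum_{\sigma\in H}\sigma$.
Then $\nu_HK_2(L)$ is contained in the image of $K_2(L^H)$.
By Theorem~\ref{thm:cyclic}, $z$ vanishes on it whenever $A/H$ is cyclic.
These elements $\nu_H$ generate the unit ideal of $\dbQ[A]$, since each complex character $\chi$ of $A$ is nonzero on $\nu_{\Ker(\chi)}$.
So the ideal they generate in $\dbZ[A]$ contains a positive integer, and this integer kills $z$.
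Hence $z=0$.
\end{proof}

\section{The structure of $K(\calG_F)$}\label{sec:Galois}

We use the Merkurjev--Suslin theorem \cite{MS82}: for a field $L$ and an integer $n$ invertible in $L$, the norm residue map $K_2(L)/n\to H^2(L,\mu_n^{\otimes2})$ is an isomorphism.
If $L$ contains $\bar\dbF_\ell$, a compatible choice of roots of unity therefore gives
\begin{equation}\label{eq:MS}
K_2(L)\otimes\dbQ_p/\dbZ_p\cong\Br(L)[p^\infty],\qquad H^2(G_L(p),\dbZ/p)\cong\Br(L)[p].
\end{equation}
The second map is induced by inflation.
It is injective by the five term sequence, and surjective because $\Br(L)[p]$ is generated by cup products.

The next theorem contains the Main Theorem.

\begin{thm}\label{thm:main}
Let $F$ be a field containing an algebraically closed field of characteristic $\ell>0$, where $\ell\neq p$.
Put $G=G_F(p)$ and $E=F(\sqrt[p^\infty]{F})$. Then:
\begin{enumerate}
\item[(a)] $\Br(E)[p^\infty]=0$;
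\item[(b)] $K(\calG_F)=[G,G]=G_E(p)$ is a free pro-$p$ group.
\end{enumerate}
\end{thm}

\begin{proof}
(a) Let $z$ be a symbol on $E$.
Each $x\in F^\times$ is a $p^r$-th power in $E$ for every $r$, so $z(x,E^\times)\subseteq\bigcap_rp^r\dbZ_p=0$.
By Corollary~\ref{cor:abelian}, $z=0$.
By \eqref{eq:MS}, the Pontryagin dual of $\Br(E)[p^\infty]$ is $\Hom(K_2(E),\dbZ_p)$, which we have just shown to be zero.

(b) Since $\theta=1$, we have $K(\calG_F)=[G,G]$.
By Kummer theory $E$ is the maximal abelian pro-$p$ extension of $F$, so $[G,G]=G_E(p)$.
By (a) and \eqref{eq:MS}, $H^2(G_E(p),\dbZ/p)=0$.
A pro-$p$ group with this property is free \cite[Prop.~3.5.17]{NSW08}.
\end{proof}

\begin{cor}
Let $F$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item[(a)] Every closed subgroup of $G_F(p)$ has a free closed commutator subgroup.
\item[(b)] Let $L/F$ be a finite subextension of the maximal pro-$p$ extension of $F$.
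Every central simple $L$-algebra of $p$-power degree is split by $LF'$ for some finite abelian $p$-extension $F'$ of $F$.
\end{enumerate}
\end{cor}

\begin{proof}
Closed subgroups of free pro-$p$ groups are free.
This gives (a), and shows that $G_{LE}(p)$ is free.
By \eqref{eq:MS}, $\Br(LE)[p^\infty]=0$, and (b) follows.
\end{proof}

\begin{rem}
The conclusion of Theorem~\ref{thm:main}(b) does not follow from the Kummerian property alone.
For example, let $S$ be a free pro-$p$ group of rank $2$.
The pair $(S\times S,1)$ is Kummerian \cite[\S8]{EQ19}, but its commutator subgroup contains $\dbZ_p^2$ and so is not free.
\end{rem}

\begin{thebibliography}{NSW08}

\bibitem[BT73]{BT73} H. Bass and J. Tate, \emph{The Milnor ring of a global field}, Algebraic $K$-theory II, Lecture Notes in Math. 342, Springer, 1973, 349--446.

\bibitem[Bec74]{Bec74} E. Becker, \emph{Euklidische K\"orper und euklidische H\"ullen von K\"orpern}, J. Reine Angew. Math. 268/269 (1974), 41--52.

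\bibitem[BH89]{BH89} F. Beukers and G. Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. 95 (1989), 325--354.

\bibitem[Bog95]{Bog95} F. A. Bogomolov, \emph{On the structure of Galois groups of the fields of rational functions}, Proc. Sympos. Pure Math. 58, Part 2, Amer. Math. Soc., 1995, 83--88.

\bibitem[EQ19]{EQ19} I. Efrat and C. Quadrelli, \emph{The Kummerian property and maximal pro-$p$ Galois groups}, J. Algebra 525 (2019), 284--310; arXiv:1707.07018.

\bibitem[Feu25]{Feu25} J. Feuerpfeil, \emph{On the Bogomolov--Positselski conjecture}, arXiv:2503.09264.

\bibitem[GS06]{GS06} P. Gille and T. Szamuely, \emph{Central Simple Algebras and Galois Cohomology}, Cambridge University Press, 2006.

\bibitem[Har09]{Har09} D. Harbater, \emph{On function fields with free absolute Galois groups}, J. Reine Angew. Math. 632 (2009), 85--103.

\bibitem[JP09]{JP09} M. Jarden and F. Pop, \emph{Function fields of one variable over PAC fields}, Doc. Math. 14 (2009), 517--523.

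\bibitem[Jou14]{Jou14} A. Joux, \emph{A new index calculus algorithm with complexity $L(1/4+o(1))$ in small characteristic}, Selected Areas in Cryptography 2013, Lecture Notes in Comput. Sci. 8282, Springer, 2014, 355--379.

\bibitem[KS10]{KS10} V. A. Koibaev and A. V. Shilov, \emph{Transvections in subgroups of the general linear group containing a nonsplit maximal torus}, J. Math. Sci. 171 (2010).

\bibitem[MS82]{MS82} A. S. Merkurjev and A. A. Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982), 1011--1046.

\bibitem[NSW08]{NSW08} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of Number Fields}, 2nd ed., Springer, 2008.

\bibitem[Pos05]{Pos05} L. Positselski, \emph{Koszul property and Bogomolov's conjecture}, Int. Math. Res. Not. 2005, no.~31, 1901--1936.

\bibitem[Pst26]{Pst26} P. Pstr\k{a}gowski, \emph{The elementary type conjecture is true}, arXiv:2612.34634.

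\bibitem[QW22]{QW22} C. Quadrelli and Th. S. Weigel, \emph{Oriented pro-$\ell$ groups with the Bogomolov--Positselski property}, Res. Number Theory 8 (2022); arXiv:2103.12438.

\bibitem[Roq73]{Roq73} P. Roquette, \emph{Principal ideal theorems for holomorphy rings in fields}, J. Reine Angew. Math. 262/263 (1973), 361--374.

\end{thebibliography}

\end{document}
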